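\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newtheorem{definition}[thm]{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathsf{val}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\title{Near Optimal Bell Violations with Polynomially Many Questions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct, for every $\eps>0$ and every large enough $K$, an explicit two-player game with at most $K$ answers and $K^{O(1/\eps^4)}$ questions that entangled players win with certainty and classical players win with probability at most $1/K^{1-\eps}$. No game with $K$ answers separates the two values by a factor larger than $K$. The Khot--Vishnoi game of [Buhrman, Regev, Scarpa, de Wolf, ToC 2012] also comes close to this limit, but it has exponentially many questions, and the question reduction of [Junge, Oikhberg, Palazuelos, J.~Math.~Phys.~2016] preserves only the ratio of the biases. We also obtain the following results.
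\begin{enumerate}
\item Noisy states: for large $n$, every state whose fidelity with $n$ EPR pairs is at least $2^{-(1-\delta)n}$ violates a Bell inequality with $O_\delta(n)$-bit questions, using only Pauli measurements. This fails at fidelity $2^{-n}$.
\item Certifying entanglement: there is a game with $O_\eps(n)$-bit questions whose value with Schmidt rank $2^k$ is $2^{k-n}$, up to a factor $2^{\eps n}$, for all $0\le k\le n$.
\item The number of questions: there is a game with $N$ questions per player, entangled value $1$ and classical value less than $4/N$. This is optimal up to the constant $4$.
\end{enumerate}
Our main proof carries the low-soundness analysis of the Grassmann test from [Minzer, Zheng, STOC 2024] over to quadratic forms in characteristic $2$.
\end{abstract}

\section{Introduction}

Bell's theorem says that two parties who share an entangled state can produce correlations that shared randomness cannot explain. Its quantitative study asks how large the advantage of entanglement can be in an experiment of a given size; see~\cite{PV} for a survey. We describe such experiments as games~\cite{CHTW}.

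\begin{definition}
A game $G$ consists of a distribution over pairs of questions $(x,y)$, a finite set of allowed answers for each question, and a predicate on tuples $(x,y,a,b)$. A verifier sends $x$ to Alice and $y$ to Bob. They answer $a$ and $b$ without communicating, and win if the predicate holds.
\begin{enumerate}
\item The classical value $\val(G)$ is the largest winning probability of players who share only randomness.
\item The value $\val^*_D(G)$ is the supremum of the winning probability of players who measure a shared pure state of Schmidt rank at most $D$. The entangled value is $\val^*(G)=\sup_D\val^*_D(G)$.
\end{enumerate}
We call $G$ a projection game if for all $x,y,a$ exactly one answer $b$ is accepted.
\end{definition}

The ratio $\val^*(G)/\val(G)$ is the \emph{violation} of $G$. Each of the three natural size parameters limits it.

\begin{fact}[See \cite{JP,PV}]\label{fact:upper}
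If Alice has at most $N$ questions and at most $K$ answers to each, then
\[
\val^*(G)\le K\cdot\val(G),\qquad \val^*(G)\le N\cdot \val(G),\qquad \val^*_D(G)\le D\cdot\val(G).
\]
\end{fact}

Applying Raz's parallel repetition theorem~\cite{Raz} to the Mermin--Peres magic square~\cite{Mermin,Peres} gives games with $\mathrm{poly}(K)$ questions, entangled value $1$ and classical value at most $K^{-\gamma}$, for a small constant $\gamma>0$. For Bell functionals, whose coefficients may be negative, the exponent $1/2$ was reached in~\cite{JPPVW,JP,Regev}. Buhrman, Regev, Scarpa and de Wolf, following~\cite{KV,KRT}, then came within polylogarithmic factors of the bounds in $K$ and $D$.

\begin{thm}[\cite{BRSW}]\label{thm:KV}
For every power of two $K$ there is a game $G$ with $K$ answers and $2^K/K$ questions per player such that $\val^*_K(G)=\Omega(1/\log^2K)$ and $\val(G)=O(1/K)$.
\end{thm}

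This game has two shortcomings. First, an experiment on $n=\log K$ EPR pairs uses questions that are about $2^n$ bits long. Second, its entangled strategy is far from perfect.

Junge, Oikhberg and Palazuelos~\cite{JOP} took up the first point. They reduced the number of questions to $\mathrm{poly}(K)$ while keeping a ratio of $\Omega(K/\log^2K)$ between the entangled and classical \emph{biases}. A ratio of biases does not give a ratio of winning probabilities, since both probabilities may be close to $1/2$. The short code~\cite{BGHMRS} also shrinks the Khot--Vishnoi construction, but not to polynomial size. To our knowledge, it has remained open whether a game with polynomially many questions can have violation $K^{1-\eps}$. This is the problem we address.

\subsection{Main Results}

\subsubsection{Near Optimal Violation with Polynomially Many Questions}

We answer the question affirmatively, with a game that has neither shortcoming.

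\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there is $C=O(1/\eps^4)$ such that for every large enough $K$ there is an explicit projection game $G$, with at most $K$ answers per question and at most $K^C$ questions per player, satisfying:
\begin{enumerate}
\item Completeness: $\val^*(G)=1$, attained by Pauli measurements on at most $\log_2K$ EPR pairs.
\item Soundness: $\val(G)\le 1/K^{1-\eps}$.
\end{enumerate}
\end{thm}

By Fact~\ref{fact:upper}, the violation is optimal up to the factor $K^\eps$, both in the number of answers and in the dimension. Theorem~\ref{thm:KV} loses only a factor $\log^2K$, so in this one respect it remains stronger. We deduce Theorem~\ref{thm:main} from the following statement, which is uniform in the field size.

\begin{thm}\label{thm:general}
There is an absolute constant $c$ with the following property. For every power of two $q$ and every $m\ge625$ there is an explicit projection game $G_{q,m}$, with at most $q^m$ answers per question and at most $q^{m^2}$ questions per player, that is won with certainty by Pauli measurements on $m\log_2q$ EPR pairs and satisfies
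\[
\val(G_{q,m})\le q^{-m+c\,m^{3/4}}.
\]
\end{thm}

For $q=2$ this is a game on $n$ EPR pairs with $n^2$-bit questions and classical value $2^{-n+O(n^{3/4})}$.

\subsubsection{Application: Nonlocality of Very Noisy States}

Let $\Phi_n$ denote the state of $n$ EPR pairs. Palazuelos~\cite{Pal} and Cavalcanti, Ac\'in, Brunner and V\'ertesi~\cite{CABV} used Theorem~\ref{thm:KV} to show that states with very low fidelity to $\Phi_n$ can violate a Bell inequality. The measurements there are specified by exponentially many bits. Ours are implemented by Clifford circuits of polynomial size.

\begin{thm}\label{thm:noise}
For every $\delta\in(0,1)$ and every large enough $n$, there is a game $G$ with $O_\delta(n)$-bit questions, and there are Pauli measurements for the players, such that the following holds. On every state $\rho$ of $n+n$ qubits with $\bra{\Phi_n}\rho\ket{\Phi_n}\ge2^{-(1-\delta)n}$, the measurements win with probability at least $2^{\delta n/2}\,\val(G)$.
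\end{thm}

A product state can have fidelity $2^{-n}$, so the exponent is the best possible. The theorem applies, for example, to many copies of any two-qubit state whose fidelity with an EPR pair exceeds $1/2$.

\subsubsection{Application: Certifying the Amount of Entanglement}

The same game determines the amount of entanglement that the players need, to within $\eps n$ qubits, even when their success probability is exponentially small.

\begin{thm}\label{thm:dim}
For every $\eps\in(0,1)$ and every large enough $n$ there is a game $G$ with $O_\eps(n)$-bit questions and $n$-bit answers such that, for all integers $0\le k\le n$,
\[
2^{k-n}\le\val^*_{2^k}(G)\le2^{k-n+\eps n}.
\]
\end{thm}

\subsubsection{Optimal Violation in the Number of Questions}

The remaining bound in Fact~\ref{fact:upper} concerns the number of questions. The best lower bound that we know of in the literature is $\Omega(\sqrt N/\log N)$, for a Bell functional~\cite{JP}. We show that this upper bound is also attained by a game of entangled value $1$.

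\begin{thm}\label{thm:questions}
For every $N\ge3$ there is a game $G$ with $N$ questions per player such that $\val^*(G)=1$ and $\val(G)<4/N$.
\end{thm}

The proof is independent of our other results. It uses the connection between magic games and planarity found by Arkhipov~\cite{Ark}, and is short enough that it may have been noticed before. The number of answers in this game is very large.

\subsection{Our Techniques}

\subsubsection{The Test of Minzer and Zheng}

Our starting point is the PCP of Minzer and Zheng~\cite{MZ}, which has alphabet size $K$ and soundness $1/K^{1-\eps}$. Its inner verifier compares a linear function on an $\ell$-dimensional space with a linear function on a random subspace of dimension $(1-\delta)\ell$.

This choice of dimensions is the idea that we borrow. Dropping $\delta\ell$ dimensions costs only a small power of the alphabet size. It also makes the eigenvalues of the test decay so fast that only $O(1/\delta)$ Fourier levels matter, even at acceptance probabilities close to $1/K$. On these levels, a theorem of Evra, Kindler and Lifshitz~\cite{EvKL} bounds all high moments of a pseudo-random set, and H\"older's inequality then loses only another small power of $K$.

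In~\cite{MZ} the relevant sets need not be pseudo-random, because a global linear function passes the test. An outer PCP is needed to rule out such strategies, and the composition makes the instance exponentially large in $K$. We cannot afford this.

\subsubsection{A Test without Global Strategies}

We change the test so that the labels differ by linear functions, but have no common origin. In characteristic $2$, the quadratic forms on $\F_q^m$ that have a given polar form $B$ differ by squares of linear forms, so there are $K=q^m$ of them. Alice receives $B$ and must choose one. Bob receives a subspace $H$ of small relative codimension together with the restriction of $B$ to $H\times\F_q^m$, and must predict her choice on $H$.

In odd characteristic both players could answer $B(x,x)/2$. In characteristic $2$ there is no such rule. Entangled players can nevertheless make a coordinated choice, because the $K$ candidates index a basis of stabilizer states, and Bob knows the stabilizers that correspond to $H$.

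Our main observation is that \emph{every} classical strategy of Alice is pseudo-random. Write quadratic forms as $x^TMx$ and view her strategy as a set of matrices. A few linear conditions on the rows and columns of $M$ still allow us to add $ww^T$ for nearly $K$ vectors $w$. This changes the form without changing its polar form, and Alice chooses at most one of the resulting forms. Hence there is nothing to decode, and no outer PCP is needed.

\subsubsection{Getting Polynomial Size}

The game has at most $q^{m^2}=K^m$ questions, so we keep $m$ constant and let $q$ grow. The moment bound on level $d$ loses a power of $q$, but the exponent does not depend on $m$. For a large constant $m$, the loss is therefore a small power of $K$.

\subsection{Open Problems}
\begin{enumerate}
\item \textbf{The loss in the violation.} Is there a game with $K$ answers, entangled value $1$ and classical value $\mathrm{polylog}(K)/K$?
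\item \textbf{The exponent $C$.} Must $C$ in Theorem~\ref{thm:main} grow as $\eps\to0$? For the ratio of biases it need not~\cite{JOP}.
\item \textbf{More players.} Is there a three-player game with $K$ answers per player, entangled value $1$ and classical value $1/K^{2-\eps}$?
\end{enumerate}

\section{Preliminaries}

\subsection{Entangled Strategies}

Given measurements $\{A_x^a\}$ and $\{B_y^b\}$, the \emph{game operator} is
\[
W=\E_{x,y}\ \sum_{(a,b)\text{ accepted}}A_x^a\otimes B_y^b.
\]
It satisfies $0\preceq W\preceq I$, and a state $\rho$ wins with probability $\tr(W\rho)$. For the maximally entangled state $\ket\Phi=K^{-1/2}\sum_{i=1}^K\ket i\ket i$ we have $\bra\Phi A\otimes B\ket\Phi=\tr(AB^T)/K$. A \emph{Pauli measurement} is the joint measurement of commuting Pauli observables. The classical value is attained by a deterministic strategy.

We include the standard proof of the upper bounds, since one of them is used later.

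\begin{proof}[Proof of Fact~\ref{fact:upper}]
Let $p(a,b\mid x,y)$ be the answer distribution of an entangled strategy. Each player's marginal does not depend on the other player's question.

For the first bound, Alice answers uniformly and Bob samples from his marginal. They output $(a,b)$ with probability at least $p(b\mid y)/K\ge p(a,b\mid x,y)/K$.

For the second, the players share a uniform question $x'$ of Alice and a sample $a'\sim p(\cdot\mid x')$. Alice answers $a'$ if $x=x'$, and Bob samples from $p(\cdot\mid x',y,a')$. With probability at least $1/N$ we have $x=x'$, and then they reproduce $p$.

For the third, take a Schmidt decomposition $\psi=\sum_{i\le D}c_i\,u_i\otimes v_i$. A product state gives a classical strategy, so $\|W^{1/2}(u_i\otimes v_i)\|^2\le\val(G)$. Hence $\|W^{1/2}\psi\|\le\sum_i|c_i|\sqrt{\val(G)}\le\sqrt{D\,\val(G)}$.
\end{proof}

\subsection{Quadratic Forms in Characteristic $2$}

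Throughout, $q$ is a power of $2$. Let $\Tr\colon\F_q\to\F_2$ be the field trace and put $\chi(z)=(-1)^{\Tr(z)}$. Squaring is an automorphism of $\F_q$, and $\chi(z^2)=\chi(z)$.

A quadratic form on $\F_q^k$ is a function $Q(x)=\sum_{i\le i'}c_{ii'}x_ix_{i'}$. Its \emph{polar form} is
\[
B_Q(x,y)=Q(x+y)+Q(x)+Q(y).
\]
This is an alternating bilinear form, meaning that $B_Q(x,x)=0$ for all $x$. We call $Q$ a \emph{refinement} of $B_Q$. These notions do not depend on the choice of basis.

\begin{fact}\label{fact:forms}
Let $B$ be an alternating form on a $k$-dimensional space $V$ over $\F_q$.
\begin{enumerate}
\item The form $B$ has exactly $q^k$ refinements. If $Q$ is one of them, they are the forms $Q+\lambda^2$ with $\lambda$ a linear form on $V$.
\item If $Q$ is a uniform refinement of $B$ and $H\subseteq V$ is a subspace, then $Q|_H$ is a uniform refinement of $B|_{H\times H}$.
\item For refinements $Q,Q'$ of $B$, the average $\E_{x\in V}\chi(Q(x)+Q'(x))$ is $1$ if $Q=Q'$ and $0$ otherwise.
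\end{enumerate}
\end{fact}

\begin{proof}
The condition $B_Q=B$ says that $c_{ii'}=B(e_i,e_{i'})$ for $i<i'$, and leaves the diagonal coefficients free. Since $\sum_ic_{ii}x_i^2=(\sum_i\sqrt{c_{ii}}\,x_i)^2$, the first item follows. The second holds because the restriction of a uniform linear form to $H$ is uniform. For the third, write $Q+Q'=\lambda^2$. The average is then $\E_x\chi(\lambda(x))$.
\end{proof}

\subsection{Pseudo-randomness over the Bilinear Scheme}

We give $\F_q^{m\times m}$ the uniform measure, and take norms and inner products of functions with respect to it. The characters are $\chi_Y(M)=\chi(\tr(Y^TM))$ for $Y\in\F_q^{m\times m}$. For a real function $f$ let
\[
\widehat f(Y)=\langle f,\chi_Y\rangle,\qquad f^{=d}=\sum_{\rank(Y)=d}\widehat f(Y)\chi_Y,\qquad f^{<r}=\sum_{d<r}f^{=d},\qquad f^{\ge r}=f-f^{<r}.
\]

\begin{definition}
A restriction of order $d$ is a nonempty set of the form
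\[
\{M: Mu_i=u_i'\text{ for }i\le d_1,\ \ v_i^TM=(v_i')^T\text{ for }i\le d_2\},
\]
where $d_1+d_2=d$ and $u_i,u_i',v_i,v_i'\in\F_q^m$. A function $f\colon\F_q^{m\times m}\to\{0,1\}$ is $(d,\eta)$-pseudo-random if its average on every restriction of order $d$ is at most $\eta$.
\end{definition}

The following level-$d$ inequality is the only substantial external result used in the proof of Theorem~\ref{thm:main}. It is due to Evra, Kindler and Lifshitz, and strengthens earlier results of~\cite{KMS,ElKL}. It follows from~\cite[Theorem 1.13, Proposition 3.6 and Theorem 5.5]{EvKL}. The derivation, with $C_0=500$, is written out in~\cite[Appendix A.1]{MZ}.

\begin{thm}\label{thm:level}
There is an absolute constant $C_0$ such that the following holds for all $q$ and $m$. If $d\ge1$, if $t\ge4$ is a power of $2$, and if $f\colon\F_q^{m\times m}\to\{0,1\}$ is $(d,\eta)$-pseudo-random, then
\[
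\|f^{=d}\|_t\le q^{C_0d^2t}\,\eta^{1-2/t}.
\]
\end{thm}

\section{The Construction of the Game}\label{sec:game}

Fix $m\ge625$ and set
\begin{equation}\label{eq:params}
V=\F_q^m,\qquad K=q^m,\qquad s=\lceil m^{3/4}\rceil,\qquad j=2s.
\end{equation}
As $m^{1/4}\ge5$, we have $j\le2m/5+2\le m/2$. The game $G_{q,m}$ is defined as follows.

\subsection{The Questions}
The verifier picks a uniform alternating form $B$ on $V$ and, independently, a uniform subspace $H\subseteq V$ of codimension $j$. Alice receives $B$. Bob receives $H$ and the restriction $B|_{H\times V}$.

Alice has $q^{m(m-1)/2}$ questions. There are at most $q^{jm}$ choices of $H$, so Bob has at most $q^{jm+m(m-1)/2}\le q^{m^2}$ questions.

\subsection{The Answers and the Constraints}
Alice answers with a refinement $Q$ of $B$. Bob answers with a refinement $R$ of $B|_{H\times H}$. By Fact~\ref{fact:forms}, they have $q^m$ and $q^{m-j}$ answers respectively. The verifier accepts if and only if
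\[
Q|_H=R.
\]
In particular, $G_{q,m}$ is a projection game.

\section{Tools for Soundness Analysis}

For $M\in\F_q^{m\times m}$, write $Q_M(x)=x^TMx$ and let $B_M(x,y)=x^T(M+M^T)y$ be its polar form. The map $M\mapsto Q_M$ is linear and onto. Thus, for uniform $M$, the form $B_M$ is a uniform alternating form, and given $B_M$, the form $Q_M$ is a uniform refinement of it.

\subsection{Every Strategy of Alice is Pseudo-random}

Given a deterministic strategy of Alice, define $f\colon\F_q^{m\times m}\to\{0,1\}$ by
\begin{equation}\label{eq:f}
f(M)=1\iff\text{Alice answers $Q_M$ to the question $B_M$}.
\end{equation}
Then $\E f=1/K$.

\begin{lemma}\label{lem:global}
For every $0\le d\le m$, the function $f$ is $(d,q^{d-m})$-pseudo-random.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be a restriction of order $d$, given by conditions on $Mu_i$ and $v_i^TM$. Let $L$ be the space of vectors $w\in V$ with $w^Tu_i=0$ and $v_i^Tw=0$ for all $i$. Then $|L|\ge q^{m-d}$. For each $w\in L$, the map $M\mapsto M+ww^T$ is a bijection of $\mathcal R$ onto itself.

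Fix $M$. We have $Q_{M+ww^T}(x)=Q_M(x)+(w^Tx)^2$. As $w$ ranges over $L$, these are distinct refinements of $B_M$, and Alice answers only one refinement of $B_M$. Therefore
\[
\sum_{w\in L}f(M+ww^T)\le1.
\]
Averaging over $M\in\mathcal R$ gives $|L|\cdot\E_{M\in\mathcal R}f(M)\le1$.
\end{proof}

\subsection{Decay of the High Levels}

For a subspace $H$ of codimension $j$, choose $\Lambda\in\F_q^{j\times m}$ with kernel $H$. For a function $\phi$ on $\F_q^{m\times m}$ define
\[
P_H\phi(M)=\E_{X\in\F_q^{j\times j}}\phi(M+\Lambda^TX\Lambda).
\]
This operator averages over a subgroup that depends only on $H$, so it is an orthogonal projection. Since $\tr(Y^T\Lambda^TX\Lambda)=\tr((\Lambda Y\Lambda^T)^TX)$, we have
\begin{equation}\label{eq:eigen}
P_H\chi_Y=\begin{cases}\chi_Y&\text{if }\Lambda Y\Lambda^T=0,\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{lem:decay}
For every $1\le r\le m$ and every real function $\phi$,
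\[
\E_H\|P_H\phi^{\ge r}\|_2^2\le2(r+1)\,q^{r^2-sr}\,\|\phi\|_2^2.
\]
\end{lemma}

\begin{proof}
A uniform $H$ is the kernel of a uniform matrix $\Lambda\in\F_q^{j\times m}$ of rank $j$. By~\eqref{eq:eigen} and Parseval's identity, it suffices to show that for each $Y$ of rank at least $r$, such a matrix satisfies $\Lambda Y\Lambda^T=0$ with probability at most $2(r+1)q^{r^2-sr}$.

A uniform matrix in $\F_q^{j\times m}$ has rank $j$ with probability at least $1-\sum_{i<j}q^{i-m}\ge1/2$. We may therefore take $\Lambda$ to be uniform among all matrices, at the cost of a factor $2$.

Split $\Lambda$ into its first $s$ rows $\Lambda_1$ and its last $s$ rows $\Lambda_2$. If $\Lambda Y\Lambda^T=0$, then every row of $\Lambda_2$ lies in the kernel of $\Lambda_1Y$. Given $\Lambda_1$, this has probability $q^{-s\cdot\rank(\Lambda_1Y)}$.

The rows of $\Lambda_1Y$ are independent and uniform in the row space of $Y$. Apply to each of them a fixed linear surjection from this row space onto $\F_q^r$. This gives a uniform matrix $Z\in\F_q^{s\times r}$ with $\rank(Z)\le\rank(\Lambda_1Y)$. There are at most $q^{r^2}$ subspaces of $\F_q^r$ of dimension $i$, and each contains all the rows of $Z$ with probability $q^{(i-r)s}$. Hence
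\[
\Pr[\Lambda Y\Lambda^T=0]\le\E_Z\,q^{-s\cdot\rank(Z)}\le\sum_{i=0}^rq^{r^2}q^{(i-r)s}q^{-si}=(r+1)\,q^{r^2-sr}.\qedhere
\]
\end{proof}

\section{Analysis of the Game}

\subsection{Completeness}

\begin{lemma}\label{lem:complete}
The game $G_{q,m}$ is won with certainty by Pauli measurements on $m\log_2q$ EPR pairs.
\end{lemma}

\begin{proof}
The players share the maximally entangled state on $\mathbb C^V\otimes\mathbb C^V$. For a quadratic form $Q$ define
\[
\ket{\psi_Q}=\frac1{\sqrt K}\sum_{x\in V}\chi(Q(x))\ket x.
\]
By Fact~\ref{fact:forms}, the vectors $\psi_Q$ with $B_Q=B$ form a real orthonormal basis. It is a basis of graph states in the sense of~\cite{HEB}. Alice measures in this basis and answers the outcome $Q$.

For $h\in V$ define the operator $S_h$ by $S_h\ket x=\chi(B(h,x))\ket{x+h}$. If $B_Q=B$, then $Q(x)+B(h,x)=Q(x+h)+Q(h)$, and so
\begin{equation}\label{eq:stab}
S_h\ket{\psi_Q}=\chi(Q(h))\ket{\psi_Q}.
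\end{equation}
For each refinement $R$ of $B|_{H\times H}$ let
\[
\Pi_R=\E_{h\in H}\chi(R(h))\,S_h.
\]
This operator involves $B$ only through $B|_{H\times V}$, so it is determined by $R$ and Bob's question. By~\eqref{eq:stab} and the third item of Fact~\ref{fact:forms}, applied on $H$,
\[
\Pi_R=\sum_{Q:\ B_Q=B,\ Q|_H=R}\ket{\psi_Q}\bra{\psi_Q}.
\]
Thus the operators $\Pi_R$ are real orthogonal projections that sum to the identity. Bob performs this measurement and answers the outcome $R$. The pair $(Q,R)$ occurs with probability $\bra{\psi_Q}\Pi_R\ket{\psi_Q}/K$, which is zero unless $Q|_H=R$. So the players always win.

Finally, choose an $\F_2$-basis of $V$, which identifies $\mathbb C^V$ with $m\log_2q$ qubits. The map $x\mapsto\Tr(B(h,x))$ is $\F_2$-linear, so each $S_h$ is a product of Pauli $X$ and $Z$ operators. By~\eqref{eq:stab} these operators are Hermitian and commute. Alice's measurement is the joint measurement of $\{S_h\}_{h\in V}$, and Bob's is that of $\{S_h\}_{h\in H}$.
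\end{proof}

\subsection{Soundness}

\begin{lemma}\label{lem:sound}
There is an absolute constant $c$ such that $\val(G_{q,m})\le q^{-m+c\,m^{3/4}}$.
\end{lemma}

\begin{proof}
Fix deterministic strategies for the players. Define $f$ by~\eqref{eq:f}, and for each $H$ define $g_H\colon\F_q^{m\times m}\to\{0,1\}$ by
\[
g_H(M)=1\iff\text{Bob answers $Q_M|_H$ to the question $(H,B_M|_{H\times V})$}.
\]
By the second item of Fact~\ref{fact:forms}, $\E g_H=q^{j-m}$.

\paragraph{The winning probability as an inner product.}
For each $B$, the event $f(M)=1$ has probability $1/K$ given $B_M=B$. Conditioned on $f(M)=1$, therefore, the form $B_M$ is uniform and $Q_M$ is Alice's answer to it. On the questions given by $B_M$ and $H$, the players then win exactly when $g_H(M)=1$. So their winning probability is
\begin{equation}\label{eq:split}
\omega=K\,\E_H\langle f,g_H\rangle=K\,\E_H\langle f^{<r},g_H\rangle+K\,\E_H\langle f^{\ge r},g_H\rangle,
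\end{equation}
where we take $r=\lceil4m/s\rceil$. Let $t$ be the power of $2$ with $m^{1/4}\le t<2m^{1/4}$. Since $m\ge625$,
\begin{equation}\label{eq:ranges}
t\ge4,\qquad r\le5m^{1/4},\qquad r^2\le m,\qquad sr\ge4m.
\end{equation}
Following~\cite[Appendix A]{MZ}, we bound the first term of~\eqref{eq:split} by H\"older's inequality and the second by the Cauchy--Schwarz inequality.

\paragraph{The low levels.}
Put $\eta=q^{r-m}\le1$. By Lemma~\ref{lem:global}, $f$ is $(d,\eta)$-pseudo-random for all $d<r$. Theorem~\ref{thm:level} gives $\|f^{=d}\|_t\le q^{C_0r^2t}\eta^{1-2/t}$ for $1\le d<r$. The same bound holds for $d=0$, because $f^{=0}=q^{-m}\le\eta$. Therefore
\[
\|f^{<r}\|_t\le r\,q^{C_0r^2t}\,q^{r-m+2m/t}.
\]
Since $g_H$ is Boolean, $\|g_H\|_{t/(t-1)}=q^{(j-m)(1-1/t)}\le q^{j-m+m/t}$. H\"older's inequality and the bound $r\le q^r$ now give, for every $H$,
\begin{equation}\label{eq:low}
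K\,\langle f^{<r},g_H\rangle\le q^{-m+C_0r^2t+2r+j+3m/t}.
\end{equation}
Here $C_0r^2t\le50\,C_0\,m^{3/4}$, and each of $2r$, $j$ and $3m/t$ is at most $4m^{3/4}$.

\paragraph{The high levels.}
Let $\Lambda$ have kernel $H$. Adding $\Lambda^TX\Lambda$ to $M$ adds $(\Lambda x)^TX(\Lambda x)$ to $Q_M(x)$, and adds $(\Lambda x)^T(X+X^T)(\Lambda y)$ to $B_M(x,y)$. Both terms vanish when $x\in H$. Hence neither $Q_M|_H$ nor $B_M|_{H\times V}$ changes, and $P_Hg_H=g_H$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:decay},
\begin{align*}
K\,\E_H\langle f^{\ge r},g_H\rangle
&=K\,\E_H\langle P_Hf^{\ge r},g_H\rangle\\
&\le K\,\Big(\E_H\|P_Hf^{\ge r}\|_2^2\Big)^{1/2}q^{(j-m)/2}\\
&\le K\,\Big(2(r+1)\,q^{r^2-sr}\,q^{-m}\Big)^{1/2}q^{(j-m)/2}
=\Big(2(r+1)\,q^{r^2-sr+j}\Big)^{1/2}.
\end{align*}
By~\eqref{eq:ranges} and $j\le m/2$, we have $r^2-sr+j\le-5m/2$ and $2(r+1)\le q^{m/2}$. So this term is at most $q^{-m}$.

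Adding it to~\eqref{eq:low}, we conclude that $\omega\le q^{-m+c\,m^{3/4}}$ with $c=50\,C_0+13$.
\end{proof}

\section{Proofs of the Main Theorems}

\subsection{Proofs of Theorems~\ref{thm:main} and~\ref{thm:general}}

Theorem~\ref{thm:general} follows from the counts in Section~\ref{sec:game} and Lemmas~\ref{lem:complete} and~\ref{lem:sound}.

For Theorem~\ref{thm:main}, let $m=\max\{625,\lceil(2c/\eps)^4\rceil\}$, so that $c\,m^{3/4}\le\eps m/2$. Given $K\ge2^m$, let $q$ be the largest power of $2$ with $q^m\le K$. Then $q^m>K/2^m$. The game $G_{q,m}$ has at most $K$ answers per question and at most $K^m$ questions per player. It is won with certainty by Pauli measurements on at most $\log_2K$ EPR pairs. Its classical value is at most
\[
(q^m)^{-(1-\eps/2)}\le2^m\,K^{-(1-\eps/2)}\le K^{-(1-\eps)},
\]
where the last inequality holds once $K\ge2^{2m/\eps}$. So we may take $C=m$.\qed

\subsection{Proof of Theorem~\ref{thm:noise}}

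Apply Theorem~\ref{thm:main} with $K=2^n$, and let each player leave any unused qubits idle. The resulting game operator $W$ on $n+n$ qubits satisfies $0\preceq W\preceq I$ and $\bra{\Phi_n}W\ket{\Phi_n}=1$. So $\Phi_n$ is an eigenvector of $W$ with eigenvalue $1$, and $W\succeq\ket{\Phi_n}\bra{\Phi_n}$. It follows that every state $\rho$ wins with probability
\begin{equation}\label{eq:fidelity}
\tr(W\rho)\ge\bra{\Phi_n}\rho\ket{\Phi_n}.
\end{equation}
Take $\eps=\delta/2$. The right side is at least $2^{-(1-\delta)n}$, while the classical value is at most $2^{-(1-\delta/2)n}$.\qed

\subsection{Proof of Theorem~\ref{thm:dim}}

Take the game of Theorem~\ref{thm:main} with $K=2^n$. The upper bound follows from the third inequality of Fact~\ref{fact:upper}. For the lower bound, let the players share $k$ EPR pairs and set their other qubits to $\ket0$. This state has Schmidt rank $2^k$ and fidelity $2^{k-n}$ with $\Phi_n$, so the bound follows from~\eqref{eq:fidelity}.\qed

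\subsection{Proof of Theorem~\ref{thm:questions}}

Call a graph $T$ \emph{magic} if there are finite-dimensional Hermitian involutions $O_e$, one for each edge, and signs $\sigma_v\in\{\pm1\}$, one for each vertex, such that:
\begin{enumerate}
\item the operators on the edges at each vertex $v$ commute, and their product is $\sigma_vI$;
\item $\prod_v\sigma_v=-1$.
\end{enumerate}
The magic square and the magic pentagram~\cite{Mermin,Peres} say precisely that $K_{3,3}$ and $K_5$ are magic; see~\cite{Ark}. A subdivision of a magic graph is magic: give all pieces of an edge the operator of that edge, and give the new vertices the sign $+1$.

Let $\mathcal T$ be the family of all subgraphs of $K_{N,N}$ that are subdivisions of $K_{3,3}$ or $K_5$. Fix operators and signs for each $T\in\mathcal T$. The game is as follows.
\begin{enumerate}
\item The verifier picks a uniform edge $xy$ of $K_{N,N}$, and sends its left endpoint $x$ to Alice and its right endpoint $y$ to Bob.
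\item A player who receives $v$ answers, for each $T\in\mathcal T$ containing $v$, with a sign for each edge of $T$ at $v$. The product of these signs must be the sign $\sigma_v$ of $T$.
\item The verifier accepts if, for each $T\in\mathcal T$ containing the edge $xy$, the two players gave this edge the same sign.
\end{enumerate}

\paragraph{Completeness.} The players share one maximally entangled state for each $T$. On it, Alice measures the operators $O_e$ at her vertex, and Bob measures the operators $O_e^T$ at his. Their outcomes have the required products. They agree on a common edge $e$, because $\bra\Phi O_e\otimes O_e^T\ket\Phi=1$.

\paragraph{Soundness.} Fix a deterministic strategy, and let $F$ be the subgraph of $K_{N,N}$ formed by the edges on which it wins. Suppose that $F$ contains some $T\in\mathcal T$. Then each edge of $T$ gets the same sign from both of its endpoints. Multiplying the constraints at all vertices of $T$ gives $\prod_v\sigma_v=1$, a contradiction. By Kuratowski's theorem, $F$ is planar. A planar bipartite graph on $2N$ vertices has at most $4N-4$ edges, so the strategy wins with probability at most $(4N-4)/N^2<4/N$.\qed

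\begin{thebibliography}{99}

\bibitem{Ark} A.~Arkhipov. Extending and characterizing quantum magic games. arXiv:1209.3819, 2012.

\bibitem{BGHMRS} B.~Barak, P.~Gopalan, J.~H{\aa}stad, R.~Meka, P.~Raghavendra and D.~Steurer. Making the long code shorter. \emph{SIAM J. Comput.} 44, 2015.

\bibitem{BRSW} H.~Buhrman, O.~Regev, G.~Scarpa and R.~de Wolf. Near-optimal and explicit Bell inequality violations. \emph{Theory of Computing} 8, 2012.

\bibitem{CABV} D.~Cavalcanti, A.~Ac\'in, N.~Brunner and T.~V\'ertesi. All quantum states useful for teleportation are nonlocal resources. \emph{Phys. Rev. A} 87, 2013.

\bibitem{CHTW} R.~Cleve, P.~H{\o}yer, B.~Toner and J.~Watrous. Consequences and limits of nonlocal strategies. In \emph{CCC}, 2004.

\bibitem{ElKL} D.~Ellis, G.~Kindler and N.~Lifshitz. An analogue of Bonami's lemma for functions on spaces of linear maps, and 2-2 games. In \emph{STOC}, 2023.

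\bibitem{EvKL} S.~Evra, G.~Kindler and N.~Lifshitz. Polynomial Bogolyubov for special linear groups via tensor rank. arXiv preprint, 2024.

\bibitem{HEB} M.~Hein, J.~Eisert and H.~J.~Briegel. Multiparty entanglement in graph states. \emph{Phys. Rev. A} 69, 2004.

\bibitem{JOP} M.~Junge, T.~Oikhberg and C.~Palazuelos. Reducing the number of questions in nonlocal games. \emph{J. Math. Phys.} 57, 2016.

\bibitem{JP} M.~Junge and C.~Palazuelos. Large violation of Bell inequalities with low entanglement. \emph{Comm. Math. Phys.} 306, 2011.

\bibitem{JPPVW} M.~Junge, C.~Palazuelos, D.~P\'erez-Garc\'ia, I.~Villanueva and M.~M.~Wolf. Unbounded violations of bipartite Bell inequalities via operator space theory. \emph{Comm. Math. Phys.} 300, 2010.

\bibitem{KRT} J.~Kempe, O.~Regev and B.~Toner. Unique games with entangled provers are easy. \emph{SIAM J. Comput.} 39, 2010.

\bibitem{KMS} S.~Khot, D.~Minzer and M.~Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. \emph{Ann. of Math.} 198, 2023.

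\bibitem{KV} S.~Khot and N.~K.~Vishnoi. The Unique Games Conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$. \emph{J. ACM} 62, 2015.

\bibitem{Mermin} N.~D.~Mermin. Simple unified form for the major no-hidden-variables theorems. \emph{Phys. Rev. Lett.} 65, 1990.

\bibitem{MZ} D.~Minzer and K.~Z.~Zheng. Near optimal alphabet-soundness tradeoff PCPs. In \emph{STOC}, 2024. Full version on arXiv.

\bibitem{Pal} C.~Palazuelos. Superactivation of quantum nonlocality. \emph{Phys. Rev. Lett.} 109, 2012.

\bibitem{PV} C.~Palazuelos and T.~Vidick. Survey on nonlocal games and operator space theory. \emph{J. Math. Phys.} 57, 2016.

\bibitem{Peres} A.~Peres. Incompatible results of quantum measurements. \emph{Phys. Lett. A} 151, 1990.

\bibitem{Raz} R.~Raz. A parallel repetition theorem. \emph{SIAM J. Comput.} 27, 1998.

\bibitem{Regev} O.~Regev. Bell violations through independent bases games. \emph{Quantum Inf. Comput.} 12, 2012.

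\end{thebibliography}

\end{document}
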